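\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\mathrm{hb}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
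\DeclareMathOperator{\vol}{vol}
\title{Construction and lattice approximation\\
of the Yang--Mills Langevin dynamics on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct the Langevin dynamics of the Yang--Mills measure on every
closed Riemannian surface, for every compact connected structure group.
It is the reversible diffusion of the $L^2$ gradient form on smeared
Wilson loops. The stationary lattice Langevin dynamics with heat-kernel
action converge to it along the dyadic refinements of any
quadrangulation. The main estimate shows that integrating out one
lattice scale increases the Dirichlet energy by at most a summable
error. We also obtain the scaling limit of the heat-bath dynamics.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

The two-dimensional Yang--Mills measure was constructed as a random
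holonomy field in \cite{GKS,Driver} on the plane, and in
\cite{Sengupta,Levy03,Levy10} on compact surfaces. Following
\cite{PW}, one expects it to be the equilibrium of the Langevin equation
\begin{equation}\label{eq:langevin}
 \partial_tA=-d_A^*F_A+\sqrt2\,\xi,
\end{equation}
where $\xi$ is space-time white noise. For the trivial bundle over the
flat torus, Chandra, Chevyrev, Hairer and Shen \cite{CCHS} constructed
this dynamics by regularity structures; a paracontrolled approach is
given in \cite{BC}. Chevyrev and Shen \cite{CS} proved that it preserves
the Yang--Mills measure and is the limit of lattice Langevin dynamics.
Stochastic quantisation has since been used to construct the
Yang--Mills--Higgs measure \cite{BCHZ}. To our knowledge, the
non-abelian dynamics has not been constructed on any other closed
surface. Nor do we know of a scaling limit, even on the torus, for the
non-abelian heat-bath algorithm \cite{Creutz}.

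We construct the dynamics on every closed surface and prove that both
lattice dynamics converge. Equation \eqref{eq:langevin} is interpreted
through its Dirichlet form, as in \cite{AR}. The results are statements
in law, in equilibrium, for the heat-kernel action. On the torus,
\cite{CCHS,CS} also give connection-valued solutions from every initial
condition and allow other actions. We do not use those results.

\subsection{The holonomy field and its gradient form}

Let $(\Sigma,g)$ be a closed connected smooth Riemannian surface, not
necessarily orientable. Write $|D|=\vol(D)$ for area. Let $G$ be a
compact connected Lie group, with an $\Ad$-invariant inner product on
its Lie algebra $\fg$. Write $|u|$ for the distance from $u\in G$ to
the identity, and $p_t$ for the heat kernel of $\frac12\Delta$ with
respect to the Haar probability. Paths are piecewise smooth immersions.

The Yang--Mills field \cite{Levy03,Levy10} is a family of $G$-valued
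random variables $h(\gamma)$, indexed by paths, with the following
properties.
\begin{enumerate}
\item[(Y1)] $h(\gamma\gamma')=h(\gamma)h(\gamma')$ and
$h(\gamma^{-1})=h(\gamma)^{-1}$.
\item[(Y2)] For an embedded graph whose faces are discs, the variables
$U_e=h(e)$ have the law
$Z^{-1}\prod_{\text{faces }P}p_{|P|}(U_{\partial P})\prod_edU_e$.
The constant $Z$ does not depend on the graph.
\item[(Y3)] If $\gamma_k\to\gamma$ uniformly, with fixed endpoints and
convergence of lengths, then $h(\gamma_k)\to h(\gamma)$ in probability.
\end{enumerate}

A \emph{Wilson observable} is a variable
$W=f(h(\ell_1),\dots,h(\ell_k))$. Here the loops
$\ell_j:[0,1]\to\Sigma$ have a common base point, and
$f\in C^\infty(G^k)$ is invariant under simultaneous conjugation. Let
$\cH$ be the real $L^2$ space of the $\sigma$-field generated by these
variables.

Wilson observables must be smeared to have finite energy. Let $\psi_s$
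be a smooth family of diffeomorphisms of $\Sigma$, indexed by an open
set $\mathcal O\subset\R^q$, such that $s\mapsto\psi_s(x)$ is a
submersion for every $x$. For $\chi\in C_c^\infty(\mathcal O)$ put
\begin{equation}\label{eq:smeared}
 F=\int\chi(s)W_s\,ds,\qquad
 W_s=f\bigl(h(\psi_s\ell_1),\dots,h(\psi_s\ell_k)\bigr).
\end{equation}
By (Y3) the integrand is continuous in $L^2$. Let $\cC$ be the linear
span of these \emph{smeared observables}.

To define the gradient of $F$, write $\gamma=\psi_s\ell_j$ and replace
the $j$th argument of $W_s$ by
$h(\gamma|_{[0,t]})e^{rX}h(\gamma|_{[t,1]})$. Denote the derivative at
$r=0$ by $\langle Y_j(s,t),X\rangle$. Set
$\Gamma_j(s,t)=\psi_s(\ell_j(t))$. The submersion property gives a
disintegration $\chi(s)\,ds\,dt=\int\kappa_{j,x}\vol(dx)$, where
$\kappa_{j,x}$ is carried by $\Gamma_j^{-1}(x)$ and has uniformly
bounded total variation. Put
\begin{equation}\label{eq:form}
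 J_F(x)=\sum_j\int\partial_t\Gamma_j\otimes Y_j\,d\kappa_{j,x},
 \qquad
 \cE(F,F')=\int_\Sigma\E\langle J_F(x),J_{F'}(x)\rangle_g\vol(dx).
\end{equation}
For a smooth connection in place of $h$, the field
$J_F(x)\in T_x\Sigma\otimes\fg$ is the $L^2$ gradient of $F$. Thus $\cE$
is the formal Dirichlet form of \eqref{eq:langevin}.

\subsection{The lattice dynamics}

A \emph{quadrangulation} is a finite family of smoothly embedded squares
$Q\simeq[0,1]^2$ which cover $\Sigma$ and meet only along whole sides or
at corners. The two parametrizations of a common side must agree up to
reversal. Dividing each triangle of a smooth triangulation into three
quadrilaterals gives an example.

Let $\Lambda_n$ be the graph obtained by dividing each square into
plaquettes of side $\eps=\eps_n=2^{-n}$. Let $\mu_n=\rho_n\,dU$ be the
law of its edge variables and $\cF_n$ the $\sigma$-field they generate.
Put $E_n=\E[\,\cdot\mid\cF_n]$. Write $\cH_n\subset\cH$ for the
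gauge-invariant part of $L^2(\mu_n)$.

For an oriented edge $e$, define $\nabla_eF\in\fg$ by the variation
$U_e\mapsto e^{rX}U_e$. If $v$ is a corner of a plaquette $P$, let $e_i$
be the side of $P$ which starts at $v$ and is parallel to the $i$th
axis. Set $\partial_i^{P,v}F=\pm\nabla_{e_i}F$, with the plus sign when
$e_i$ points in the positive direction. In the coordinates of a square
write $\vol=\varrho\,dx$ and $\mathsf m_{ij}=g_{ij}/\varrho$. Let $x_P$
be the centre of $P$, and define
\begin{equation}\label{eq:lattice-form}
 \cE_n(F,F')=\frac14\sum_{P,v}\sum_{i,j=1}^2\mathsf m_{ij}(x_P)\,
      \E\langle\partial_i^{P,v}F,\partial_j^{P,v}F'\rangle.
\end{equation}
The generator $L_n$ of this form is elliptic and commutes with gauge
transformations. Let $U^n_t$ be its stationary diffusion. In conformal
coordinates $\mathsf m=I$ and $\cE_n(F,F)=\sum_e\E|\nabla_eF|^2$, which
gives the usual lattice Langevin dynamics.

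Let $v_n(x)$ be the vertex of $\Lambda_n$ obtained by rounding the
coordinates of $x$, with a fixed rule for ties. For a path $\gamma$,
let $\gamma^n$ join the vertices $v_n(\gamma(l\eps))$, $0\le l\le2^n$,
by shortest lattice paths, again chosen by a fixed rule. Replacing each
$\psi_s\ell_j$ in \eqref{eq:smeared} by $(\psi_s\ell_j)^n$ defines a
smooth function $F^{(n)}\in\cH_n$.

\subsection{Main results}

\begin{theorem}\label{thm:form}
The space $\cC$ is dense in $\cH$, and $\cE$ is well defined and
closable on $\cC$. Its closure is a conservative Dirichlet form. If
$(T_t)$ is the associated semigroup, then for every quadrangulation
\begin{equation}\label{eq:semigroup-limit}
 e^{tL_n}E_nF\longrightarrow T_tF\quad\text{in }L^2,
 \qquad F\in\cH,\ t\ge0.
\end{equation}
\end{theorem}

In particular, the limit does not depend on the quadrangulation. Choose
smeared observables $(F_k)_{k\in\N}$ with dense span in $\cH$, and let
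$\nu$ be their joint law. This identifies $\cH$ with $L^2(\R^\N,\nu)$.

\begin{theorem}\label{thm:paths}
The processes $(F_k^{(n)}(U^n_t))_{k\in\N}$ converge in law in
$C([0,\infty),\R^\N)$. The limit is a stationary reversible Markov
process with marginal $\nu$ and semigroup $(T_t)$.
\end{theorem}

Both theorems hold, with the same proofs, if the metric in
\eqref{eq:form} and \eqref{eq:lattice-form} is replaced by one which has
the same area measure and is only continuous on each closed square. An
example is $g_\square=\varrho\,dx^2$, for which $\mathsf m=I$. For the
standard grid on the flat square torus, $g_\square=g$.

In the heat-bath dynamics, each edge $e$ is resampled from its
conditional law at rate $c_e=|P|^{-1}+|P'|^{-1}$, where $P,P'$ are the
adjacent plaquettes. Let $\Pi_e$ be conditional expectation given the
other edges. The generator is $L_n^\hb=\sum_ec_e(\Pi_e-1)$.

\begin{theorem}\label{thm:heat-bath}
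Fix a quadrangulation and let $(T_t^\square)$ be the semigroup for
$g_\square$. Then $e^{tL_n^\hb}E_nF\to T_t^\square F$ in $L^2$ for every
$F\in\cH$ and $t\ge0$.
\end{theorem}

Section~\ref{sec:fields} places all lattice gradients in one Hilbert
space and lifts them from one scale to the next.
Section~\ref{sec:one-scale} shows that this lift almost intertwines
gradients with conditional expectation. Section~\ref{sec:limit}
constructs the limiting gradient and shows that $\cC$ is a core for it.
Section~\ref{sec:convergence} proves Theorems~\ref{thm:form}
and~\ref{thm:paths} by a variant of Mosco convergence \cite{Mosco}, and
shows that the dynamics preserves the type of the bundle.
Section~\ref{sec:heat-bath} proves Theorem~\ref{thm:heat-bath}.

\section{Lattice fields and their lifts}\label{sec:fields}

Fix a quadrangulation. Levels $n$ are assumed sufficiently large, and
constants do not depend on them. A quantity is \emph{negligible} if it
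is $O(\eps^k)$ for every $k$, uniformly over edges and plaquettes.

\subsection{Small loops and staircases}

We use two standard heat-kernel estimates, valid for $0<t\le|\Sigma|$.
On a fixed ball around $0\in\fg$,
\begin{equation}\label{eq:heat-local}
 p_t(e^x)=t^{-\dim G/2}\exp\Bigl(-\frac{|x|^2}{2t}+\beta_t(x)\Bigr),
 \qquad\sup_t\|\beta_t\|_{C^2}<\infty.
\end{equation}
On the whole group,
\begin{equation}\label{eq:heat-global}
 p_t(u)\le Ct^{-\dim G/2}e^{-|u|^2/(Ct)},\qquad
 |\nabla^k\log p_t|\le Ct^{-k}\quad(k=1,2).
\end{equation}
See \cite{BenArous} and \cite[Chapter~5]{Hsu}, respectively.

\begin{lemma}\label{lem:small-loops}
\begin{enumerate}
\item[(a)] For fixed $c>0$ and plaquettes $P$ of $\Lambda_n$,
the probability that $|U_{\partial P}|>c\eps^{7/8}$ is negligible.
\item[(b)] Let $\gamma,\gamma'$ be paths in one square with the same
endpoints, along both of which one given coordinate is nondecreasing.
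Then $\E|h(\gamma)h(\gamma')^{-1}|^2$ is at most $C$ times the area
between them.
\item[(c)] The supremum of $\E|h(\ell)|$ over loops of length at most
$r$ tends to zero with $r$.
\end{enumerate}
\end{lemma}

Call a path \emph{transverse} if it avoids the corners of the squares
and meets their sides only transversally, at smooth interior points of
the path.

\begin{lemma}\label{lem:staircase}
Let $\gamma$ be transverse. Let $\gamma^n_l$ consist of the first $l$
blocks of $\gamma^n$, and let $\theta_l$ be a path of length $O(\eps)$
from $\gamma(l\eps)$ to $v_n(\gamma(l\eps))$. Then
\[
 \max_l\E\bigl|h(\gamma|_{[0,l\eps]})^{-1}
       h(\theta_0\gamma_l^n\theta_l^{-1})\bigr|\longrightarrow0.
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:loops}.

Using local stream functions, choose divergence-free vector fields
$\xi_1,\dots,\xi_q$ which span every tangent space of $\Sigma$. Let
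\begin{equation}\label{eq:area-flow}
 \psi^\circ_s=\text{the time-one flow of }\textstyle\sum_is_i\xi_i .
\end{equation}
For small $s$ this family is admissible in \eqref{eq:smeared}, and it
preserves area. By (Y3), every Wilson observable is the limit of the
corresponding $W_s$ as $s\to0$. Products of Wilson observables are
Wilson observables, since a base point can be moved by conjugation.
Hence $\cC$ is dense in $\cH$.

For any admissible family, parametric transversality shows that
$\psi_s\ell_j$ is transverse for almost every $s$.
Lemma~\ref{lem:staircase} and dominated convergence give
\begin{equation}\label{eq:Fn-limit}
 F^{(n)}\longrightarrow F\quad\text{in }L^2.
\end{equation}
Thus $\bigcup_n\cH_n$ is dense in $\cH$. By gauge invariance $E_n$ maps
$\cH$ onto $\cH_n$, and $E_nF\to F$ for $F\in\cH$.

\subsection{A common space for the gradients}

A \emph{lattice field} on $\Lambda_n$ is a family $B=(B_e)$ of
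$\cF_n$-measurable $\fg$-valued variables, indexed by oriented edges,
with $B_{e^{-1}}=-\Ad(U_e^{-1})B_e$. The gradient
$\nabla^nF=(\nabla_eF)_e$ is an example. Counting each edge once, set
\[
 \|B\|^2=\sum_e\E|B_e|^2,\qquad
 \|B\|_*=\eps^{-1}\max_e\|B_e\|_{L^\infty}.
\]

For $x=(x_1,x_2)$ in a square $Q$, let $\sigma_x$ be the polygonal path
$(0,0)\to(x_1,0)\to x$ in $Q$. If $\tau$ is a lattice path in $Q$ from
$v$ to $v'$ with a bounded number of edges, then
Lemma~\ref{lem:small-loops}(b), applied to each edge, gives
\begin{equation}\label{eq:frame}
 \E|h(\sigma_v\tau\sigma_{v'}^{-1})|^2\le C\eps.
\end{equation}

Let $\cK$ be the $L^2$ space of $\fg^2$-valued random fields on the
disjoint union of the squares. We use coordinate Lebesgue measure and
the $\sigma$-field generated by all the $\cF_n$. On the quarter of a
plaquette $P$ at its corner $v$, set
\[
 (\jmath_nB)_i=\pm\eps^{-1}\Ad(h(\sigma_v))B_{e_i},\qquad i=1,2,
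\]
with the edges and signs of \eqref{eq:lattice-form}. Each edge is used
in four quarters, so $\jmath_n$ is an isometry into $\cK$. Put
$D_n=\jmath_n\nabla^n$. If $\mathsf m_n$ equals $\mathsf m(x_P)$ on $P$,
then
\begin{equation}\label{eq:form-in-K}
 \cE_n(F,F')=\langle\mathsf m_nD_nF,D_nF'\rangle_\cK,
 \qquad\mathsf m_n\to\mathsf m\text{ uniformly}.
\end{equation}

\subsection{The lift}\label{sec:lift}

The lift is a covariant form of Whitney interpolation. Fix an
orientation of each edge $e$ of $\Lambda_n$. In a plaquette $P$ adjacent
to $e$, use coordinates in which $P=[0,2]^2$ and $e$ runs from $(0,0)$
to $(2,0)$. For $j,k\in\{0,1\}$, call the edge $e'$ of $\Lambda_{n+1}$
from $(j,k)$ to $(j+1,k)$ a \emph{child} of $e$. Attach to it the path
and weight
\[
 \tau_{e'}:\ (0,0)\to(j,0)\to(j,k),\qquad
 \alpha_{e'}=\begin{cases}1/2,&k=0,\\1/4,&k=1.\end{cases}
\]
The two adjacent plaquettes share the children with $k=0$, so $e$ has
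six children. For each $e$, form the lattice field which equals
$\alpha_{e'}\Ad(h(\tau_{e'}))^{-1}B_e$ on each child $e'$ and vanishes
on the other edges. Let $I_nB$ be the sum of these fields, and put
$I_{m,n}=I_{m-1}\cdots I_n$.

Define the oscillation
\[
 \omega(B)=\max_{i,P}\ \sup_{x,x'\in P}
  \|(\jmath_nB)_i(x)-(\jmath_nB)_i(x')\|_{L^2(\Prob)}.
\]

\begin{lemma}\label{lem:lift}
We have $\|I_nB\|\le\|B\|$ and $\|I_nB\|_*\le\|B\|_*$. If
$\|B\|_*<\infty$, then $\jmath_mI_{m,n}B$ converges in $\cK$ as
$m\to\infty$. Its limit $B_\infty$ satisfies
\[
 \|B_\infty\|\le\|B\|,\qquad
 \|B_\infty-\jmath_nB\|\le C\bigl(\omega(B)+\eps_n^{1/2}\|B\|_*\bigr).
\]
\end{lemma}

\begin{proof}
On each half of $e$, the lift has norm $|B_e|/2$. On an edge midway
between opposite sides $e,\tilde e$ of a plaquette, its norm is at most
$(|B_e|+|B_{\tilde e}|)/4$, and its square is at most
$(|B_e|^2+|B_{\tilde e}|^2)/8$. The total coefficient of $|B_e|^2$ is
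therefore at most $2/4+4/8=1$. This proves the first two bounds.

Let $b^-$ and $b^+$ be values of $(\jmath_nB)_1$ on a lower and an upper
quarter of $P$. Inside $P$, the component $(\jmath_{n+1}I_nB)_1$ is
computed from an edge on the lower side, the middle line or the upper
side. By \eqref{eq:frame} it equals, respectively,
\[
 b^-,\qquad\tfrac12(b^-+b^+),\qquad b^+,
\]
up to an error of at most $C\eps^{1/2}\|B\|_*$ in $L^2(\Prob)$. A
plaquette of $\Lambda_{n+1}$ involves only two consecutive values in
this list. The second component is treated in the same way. Hence
\begin{align*}
 \omega(I_nB)&\le\tfrac12\omega(B)+C\eps^{1/2}\|B\|_*,\\
 \|\jmath_{n+1}I_nB-\jmath_nB\|&\le C\omega(B)+C\eps^{1/2}\|B\|_*.
\end{align*}
Iteration gives
$\omega(I_{m,n}B)\le2^{n-m}\omega(B)+C\eps_m^{1/2}\|B\|_*$.
Summing the increments completes the proof.
\end{proof}

A \emph{test field} is an element $A=\Phi\,a(x)$ of $\cK$, where $\Phi$
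is bounded and $\cF_k$-measurable for some $k$, and $a$ is smooth,
deterministic and supported in the interior of one square. Test fields
span a dense subspace of $\cK$. For $n\ge k$ and an edge $e$ leaving $v$
in the positive $i$th direction, put
\[
 A^n_e=\eps\Phi\Ad(h(\sigma_v))^{-1}a_i(v).
\]
By \eqref{eq:frame},
$\omega(A^n)+\|\jmath_nA^n-A\|\le C_A\eps^{1/2}$.
Lemma~\ref{lem:lift} therefore gives
\begin{equation}\label{eq:tests}
 \jmath_nA^n\longrightarrow A,\qquad
 (A^n)_\infty\longrightarrow A\quad\text{in }\cK.
\end{equation}

\section{Conditional expectation across one scale}\label{sec:one-scale}

The gradient of a conditional expectation is the conditional
expectation of a lifted gradient, plus a covariance with a centred
score. This identity is standard in two-scale arguments \cite{GOVW}; in
\cite[Section~7]{Cai} it is used to transfer form domains to a factor.
Here the leading Gaussian terms in the score cancel, and the covariance
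is a small error.

\subsection{Conditioned products}

\begin{lemma}\label{lem:conditioned}
Let $k\in\{2,4\}$, let $a_1,\dots,a_k$ be comparable to $\eps^2$, and
put $a=\sum a_i$. For $|u|\le\eps^{7/8}$, let $\pi$ be the probability
on $G^{k-1}$ with density
\[
 p_a(u)^{-1}\prod_{i=1}^kp_{a_i}(w_i),\qquad
 w_k=(w_1\cdots w_{k-1})^{-1}u.
\]
Let $K=\{|w_i|\le\eps^{3/4}\text{ for all }i<k\}$. Then $\pi(K^c)$ is
negligible, and for smooth $f$,
\begin{equation}\label{eq:weak-poincare}
 \Var_\pi f\le C\eps^2\int|\nabla f|^2d\pi+4\pi(K^c)\|f\|_\infty^2.
\end{equation}
For $k=2$, the factor $C\eps^2$ can be replaced by
$(1+C\eps^{1/4})/(a_1^{-1}+a_2^{-1})$.
\end{lemma}

\begin{proof}
Equations \eqref{eq:heat-local} and \eqref{eq:heat-global} give
$\pi(K^c)\le\eps^{-C}\exp(C\eps^{-1/4}-c\eps^{-1/2})$.

On $K$ write $w_i=e^{x_i}$ and $u=e^y$. Then
\begin{equation}\label{eq:BCH}
 \max_{i\le k}|x_i|\le C\eps^{3/4},\qquad
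 y=x_1+\dots+x_k+O(\eps^{3/2}).
\end{equation}
In the coordinates $(x_i)_{i<k}$ the set $K$ is convex. Up to a constant
and a factor $1+O(\eps^{1/4})$, the density on it is
\[
 \exp\Bigl(-\sum_{i<k}\frac{|x_i|^2}{2a_i}
       -\frac{|y-\sum_{i<k}x_i|^2}{2a_k}\Bigr).
\]
The quadratic form has Hessian at least $c\eps^{-2}$, and exactly
$a_1^{-1}+a_2^{-1}$ when $k=2$. The Brascamp--Lieb inequality \cite{BL}
bounds the Poincar\'e constant of this Gaussian, restricted to a convex
set, by the reciprocal of that lower bound. The change of density and
of metric costs a factor $1+O(\eps^{1/4})$. Finally, bound $\Var_\pi f$
by the mean square deviation of $f$ from its mean on $K$.
\end{proof}

\subsection{The gradient identity}

For $F\in\cH_n$ put $N_n(F)=\|F\|_\infty+\|\nabla^nF\|$. This is
infinite unless $F$ is bounded and belongs to $H^1(\mu_n)$.

\begin{proposition}\label{prop:one-scale}
Let $F\in\cH_{n+1}$ with $N_{n+1}(F)<\infty$. For every lattice field
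$B$ on $\Lambda_n$,
\begin{align}
 \|F-E_nF\|_2&\le C\eps\,N_{n+1}(F),\label{eq:one-variance}\\
 \bigl|\langle\nabla^nE_nF,B\rangle
       -\langle\nabla^{n+1}F,I_nB\rangle\bigr|
   &\le C\eps^{1/2}N_{n+1}(F)\|B\|.\label{eq:one-gradient}
\end{align}
\end{proposition}

\begin{proof}
Smoothing by the heat semigroup of the product group preserves gauge
invariance and the supremum bound. We may therefore assume that $F$ is
smooth.

For an edge $e$ of $\Lambda_n$ and $X\in\fg$, consider the vector field
\[
 V_e^X=\sum_{e'\text{ child of }e}\alpha_{e'}
    \bigl\langle\Ad(h(\tau_{e'}))^{-1}X,\nabla_{e'}\bigr\rangle.
\]
The path $\tau_{e'}$ does not contain $e'$, so $V_e^X$ has zero
divergence for Haar measure. It moves $U_e$ with velocity $XU_e$ and
fixes the other edges of $\Lambda_n$. Thus
$V_e^X\varphi=\langle X,\nabla_e\varphi\rangle$ for smooth functions
$\varphi$ of those edges. Integrate $V_e^X(F\varphi)$ by parts against
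$\mu_{n+1}$, and $\langle X,\nabla_e(\varphi E_nF)\rangle$ against
$\mu_n$. Subtracting the two identities gives
\begin{equation}\label{eq:compression}
 \langle X,\nabla_eE_nF\rangle=E_nV_e^XF+\langle X,R_e\rangle,
 \qquad R_e=E_n[F\eta_e],
\end{equation}
where $\langle X,\eta_e\rangle=V_e^X\log(\rho_{n+1}/\rho_n)$. The choice
$F=1$ shows that $E_n\eta_e=0$. Taking $X=B_e$ and summing, the left
side of \eqref{eq:one-gradient} becomes $|\langle R,B\rangle|$. It
remains to estimate $R$.

We have $\eta_e=\eta_{e,P}+\eta_{e,P'}$, with one term for each adjacent
plaquette. In the coordinates of Section~\ref{sec:lift}, let $w_{jk}$ be
the holonomy of the loop which follows $(0,0)\to(j,0)\to(j,k)$, circles
$[j,j+1]\times[k,k+1]$ anticlockwise, and returns by the same path. With
$(w_1,w_2,w_3,w_4)=(w_{10},w_{11},w_{00},w_{01})$, we have
$w_1w_2w_3w_4=U_{\partial P}$. Let $a_i$ be the corresponding areas and
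$a=|P|$.

Up to conjugation, $V_e^X$ moves $w_{jk}$ with velocity
$\alpha Xw_{jk}-\alpha'w_{jk}X$. Here $\alpha$ and $\alpha'$ are the
weights of the lower and upper edges of the small plaquette, the top
side of $P$ having weight zero. In every case $\alpha-\alpha'=1/4$.
Since $p_t$ is central,
\begin{equation}\label{eq:score}
 \eta_{e,P}=\frac14\sum_{i=1}^4\nabla\log p_{a_i}(w_i)
                   -\nabla\log p_a(w_1w_2w_3w_4).
\end{equation}

Let $\cF_n^+$ be generated by the halves of the edges of $\Lambda_n$.
On functions invariant under gauge transformations at the new vertices,
conditioning on $\cF_n^+$ is the same as applying $E_n$. This holds for
$F$, $\eta_e$ and $F\eta_e$. Given $\cF_n^+$, the interiors of distinct
plaquettes are independent. Write $\E_P$, $\Var_P$ and $\Cov_P$ for
integration over the four edges interior to $P$, all other edges being
fixed. Since $\E_P\eta_{e,P}+\E_{P'}\eta_{e,P'}=E_n\eta_e=0$,
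\begin{equation}\label{eq:remainder}
 R_e=\E\bigl[\Cov_P(F,\eta_{e,P})+\Cov_{P'}(F,\eta_{e,P'})
                 \bigm|\cF_n^+\bigr].
\end{equation}

Use the gauge freedom at the centre of $P$ to make the edge from $(1,0)$
to $(1,1)$ trivial. The other three interior edges are then determined
successively by $w_1,w_2,w_3$. This change of variables preserves Haar
measure and is uniformly bi-Lipschitz. Under $\E_P$, the law of
$(w_1,w_2,w_3)$ is the measure $\pi$ of Lemma~\ref{lem:conditioned},
with $u=U_{\partial P}$.

Suppose that $|U_{\partial P}|\le\eps^{7/8}$. Smoothness of $\varrho$
gives $4a_i=a(1+O(\eps))$. On $K$, equations \eqref{eq:heat-local},
\eqref{eq:BCH} and \eqref{eq:score} therefore yield
\[
 \eta_{e,P}=\frac ya-\sum_{i=1}^4\frac{x_i}{4a_i}+O(1)=O(\eps^{-1/2}).
\]
Everywhere, $|\eta_{e,P}|\le C\eps^{-2}$ by \eqref{eq:heat-global}.
Hence $\E_P|\eta_{e,P}|^2\le C\eps^{-1}$ under our supposition. The
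supposition fails with negligible probability by
Lemma~\ref{lem:small-loops}(a). Cauchy--Schwarz and
\eqref{eq:weak-poincare} now give
\begin{align*}
 \E\Var_PF&\le C\eps^2\sum_{e'\text{ interior to }P}\E|\nabla_{e'}F|^2
                +C\eps^4\|F\|_\infty^2,\\
 \E|\Cov_P(F,\eta_{e,P})|^2
   &\le C\eps\sum_{e'\text{ interior to }P}\E|\nabla_{e'}F|^2
                +C\eps^4\|F\|_\infty^2.
\end{align*}
There are $O(\eps^{-2})$ plaquettes. The first bound and the conditional
Efron--Stein inequality prove \eqref{eq:one-variance}. The second bound
and \eqref{eq:remainder} give $\|R\|^2\le C\eps N_{n+1}(F)^2$, which
proves \eqref{eq:one-gradient}.
\end{proof}

Since $I_n$ is a contraction, the proposition gives
\[
 N_n(E_nF)\le(1+C\eps_n^{1/2})N_{n+1}(F).
\]
The errors are summable in $n$. For all $m>n$ and $F\in\cH_m$, iteration
yields
\begin{gather}
 N_n(E_nF)\le CN_m(F),\qquad
 \|F-E_nF\|_2\le C\eps_nN_m(F),\label{eq:many-variance}\\
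 \bigl|\langle\nabla^nE_nF,B\rangle
       -\langle\nabla^mF,I_{m,n}B\rangle\bigr|
   \le C\eps_n^{1/2}N_m(F)\|B\|.\label{eq:many-gradient}
\end{gather}

\section{The limiting gradient and its core}\label{sec:limit}

\subsection{Compactness}

Set $\cD=\{F\in\cH:\sup_nN_n(E_nF)<\infty\}$. Its elements are bounded.

\begin{proposition}\label{prop:compactness}
For $F\in\cD$, the limit $DF=\lim_nD_nE_nF$ exists in the norm of $\cK$.
Suppose that $m_k\to\infty$, $F_k\in\cH_{m_k}$ and
$\sup_kN_{m_k}(F_k)<\infty$. Then $(F_k)$ is precompact in $L^2$. If
$F_k\to F$ in $L^2$, then $F\in\cD$ and $D_{m_k}F_k\to DF$ weakly in
$\cK$.
\end{proposition}

\begin{proof}
For fixed $n$, the first bound in \eqref{eq:many-variance} and Rellich's
theorem make $(E_nF_k)_k$ precompact. The second bound then makes
$(F_k)$ precompact.

Suppose that $F_k\to F$. For fixed $n$, $\nabla^nE_nF_k$ converges
weakly to $\nabla^nE_nF$. Thus \eqref{eq:many-variance} gives $F\in\cD$.
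Let $J$ be a weak limit point of $D_{m_k}F_k$. For $\|B\|_*<\infty$,
Lemma~\ref{lem:lift} allows us to pass to the limit in
\eqref{eq:many-gradient}:
\[
 \bigl|\langle D_nE_nF,\jmath_nB\rangle-\langle J,B_\infty\rangle\bigr|
       \le C\eps_n^{1/2}\|B\|.
\]
The supremum over $B$ gives $\|D_nE_nF\|\le\|J\|+C\eps_n^{1/2}$. The
choice $B=A^n$ and \eqref{eq:tests} show that $D_nE_nF\to J$ weakly.
Together these facts give convergence in norm. In particular, $J$ depends
only on $F$. The first assertion follows on taking $F_k=E_kF$.
\end{proof}

We shall use the following consequence. If $F_k\in\cD$ and $F_k\to F$
in $L^2$, then
\begin{equation}\label{eq:weak-closed}
 \sup_k\bigl(\|F_k\|_\infty+\|DF_k\|\bigr)<\infty
 \quad\Longrightarrow\quad
 F\in\cD\text{ and }DF_k\to DF\text{ weakly}.
\end{equation}
Indeed, choose $m_k\to\infty$ with
$\|E_{m_k}F_k-F_k\|_2+\|D_{m_k}E_{m_k}F_k-DF_k\|\to0$, and apply the
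proposition to $E_{m_k}F_k$.

\subsection{The gradient of a smeared observable}

\begin{proposition}\label{prop:identification}
Every smeared observable $F$ belongs to $\cD$. In the coordinates of
each square,
\begin{equation}\label{eq:identification}
 (DF)_i(x)=\varrho(x)\Ad(h(\sigma_x))J_F^i(x).
\end{equation}
\end{proposition}

\begin{proof}
Each of the $\eps^{-1}$ blocks of $(\psi_s\ell_j)^n$ has a bounded
number of edges. By the submersion property, the parameters
$s\in\operatorname{supp}\chi$ for which a given block contains a given
edge have measure $O(\eps^2)$. Hence, at every configuration,
\begin{equation}\label{eq:Fn-gradient}
 |\nabla_eF^{(n)}|\le C_F\eps,\qquad
 \sum_e|\nabla_eF^{(n)}|^2\le C_F.
\end{equation}
By \eqref{eq:Fn-limit} and Proposition~\ref{prop:compactness},
$F\in\cD$. For a test field $A=\Phi a$ supported in a square $Q$,
\eqref{eq:tests} also gives
\begin{equation}\label{eq:pairing}
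 \langle DF,A\rangle=\lim_n\langle\nabla^nF^{(n)},A^n\rangle.
\end{equation}

Fix $j$, and fix $s$ such that all the loops $\gamma_i=\psi_s\ell_i$ are
transverse. For $x=\gamma_j(t)$ in $Q$, set
\[
 \widehat Y(t)=\Ad(h(\sigma_x))Y_j(s,t),\qquad
 \vartheta=\sigma_x(\gamma_j|_{[0,t]})^{-1}.
\]
By conjugation invariance, $\widehat Y(t)$ is the gradient of $f$ in its
$j$th argument, evaluated at
$(h(\vartheta\gamma_i\vartheta^{-1}))_i$. By (Y3) it is continuous in
$L^2$.

Let $v_l=v_n(\gamma_j(l\eps))$. Consider a step of the $l$th block of
$\gamma_j^n$, along the edge which leaves $v$ in the positive $i$th
direction. Its contribution to \eqref{eq:pairing}, before integration in
$s$, is
\[
 \pm\eps\,\E\bigl[\Phi\langle\widehat Y^n,a_i(v)\rangle\bigr].
\]
The sign is the direction of the step, and $\widehat Y^n$ is given by
the formula for $\widehat Y$ with the lattice paths in place of the
smooth ones. Lemmas~\ref{lem:staircase} and~\ref{lem:small-loops}(b),(c)
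show that $\widehat Y^n-\widehat Y(l\eps)\to0$ in $L^1$, uniformly over
the steps with $a(v)\ne0$. The total contribution of $\gamma_j^n$ is
therefore
\[
 \sum_l\varphi(l\eps)\cdot(v_{l+1}-v_l)+o(1),\qquad
 \varphi_i(t)=\E\bigl[\Phi\langle\widehat Y(t),a_i(\g_j(t))\rangle\bigr],
\]
where $\g_j=\gamma_j$. This sum tends to $\int\varphi\cdot d\gamma_j$.
For $C^1$ functions $\varphi$, that follows by summation by parts. It
extends to continuous $\varphi$ because the lattice paths have bounded
length. Sum over $j$ and integrate against $\chi(s)\,ds$ by dominated
convergence. Disintegrating as in \eqref{eq:form} gives
\eqref{eq:identification}.
\end{proof}

Since $\mathsf m=g/\varrho$, we conclude that
\begin{equation}\label{eq:extended-form}
 \cE(F,F')=\langle\mathsf mDF,DF'\rangle_\cK
\end{equation}
on $\cC$. In particular, $\cE$ does not depend on how its arguments are
represented. We use \eqref{eq:extended-form} to extend it to $\cD$.

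\subsection{Approximation by smeared observables}

\begin{proposition}\label{prop:core}
The space $\cC$ is dense in $\cD$ for the norm $\|F\|_2+\|DF\|$.
\end{proposition}

\begin{proof}
Let $F\in\cD$. Choose smooth $F_n\in\cH_n$ with $F_n\to F$ and
$\sup_nN_n(F_n)<\infty$. Gauge fixing on a spanning tree expresses $F_n$
as a Wilson observable. Let $F_{n,s}$ be the same function evaluated at
$(h(\psi_s^\circ e))_e$, with $\psi^\circ_s$ as in \eqref{eq:area-flow}.
Since $\psi_s^\circ$ preserves area, these variables have law $\mu_n$ by
(Y2). Fix a smooth probability density $\chi$ with compact support in
$\R^q$, and put
\[
 \chi_n(s)=\eps^{-q}\chi(s/\eps),\qquad
 \widetilde F_n=\int\chi_n(s)F_{n,s}\,ds\in\cC.
\]
For $k\le n$, equality in law gives
\[
 \|F_{n,s}-F\|_2\le\|F_n-F_k\|_2+\|F_{k,s}-F_k\|_2+\|F_k-F\|_2.
\]
Let $n\to\infty$, using (Y3), and then $k\to\infty$. It follows that
$\widetilde F_n\to F$.

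In the definition of $J_{\widetilde F_n}$, collect all passages of the
loops through the same edge $e$. Their signed insertion vectors add up
to a vector of norm $|\nabla_eF_n|$, evaluated on the shifted lattice.
Denote this norm by $b_e(s)$. Parametrize $e$ by $[0,1]$, so that
$\psi_s^\circ(e(t))$ has speed at most $C\eps$. Let $\kappa_{e,x}$
disintegrate $\chi_n(s)\,ds\,dt$ along this map. Its mass is at most
$C\eps^{-2}$, and for given $x$ it vanishes except for a bounded number
of edges. Cauchy--Schwarz gives
\[
 |J_{\widetilde F_n}(x)|^2
 \le\Bigl(C\eps\sum_e\int b_e\,d\kappa_{e,x}\Bigr)^2
 \le C\sum_e\int b_e^2\,d\kappa_{e,x}.
\]
Consequently,
\[
 \cE(\widetilde F_n,\widetilde F_n)
 \le C\sum_e\int\chi_n(s)\,\E b_e(s)^2\,ds=C\|\nabla^nF_n\|^2.
\]
By \eqref{eq:weak-closed}, $D\widetilde F_n\to DF$ weakly. Mazur's lemma
gives convex combinations which converge in the required norm.
\end{proof}

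\section{Convergence of the Langevin dynamics}\label{sec:convergence}

\subsection{Proof of Theorem~\ref{thm:form}}\label{sec:proof-form}

Fix $\lambda>0$ and a bounded $H\in\cH$, and put
$u_n=(\lambda-L_n)^{-1}E_nH\in\cH_n$. Then
\[
 \|u_n\|_\infty\le\|H\|_\infty/\lambda,\qquad
 \cE_n(u_n,u_n)\le\|H\|_2^2/\lambda.
\]
By Proposition~\ref{prop:compactness}, each subsequence has a further
subsequence along which $u_n\to u\in\cD$ in $L^2$ and $D_nu_n\to Du$
weakly. Test the resolvent equation with $E_nF$, where $F\in\cD$. Since
$D_nE_nF\to DF$ in norm, \eqref{eq:form-in-K} gives
\begin{equation}\label{eq:resolvent}
 \lambda\langle u,F\rangle+\cE(u,F)=\langle H,F\rangle,\qquad F\in\cD.
\end{equation}
This equation has at most one solution in $\cD$. Thus the whole sequence
converges. Denote its limit by $\mathcal R_\lambda H$.

To prove closability, let $F\in\cD$ and
$F_\lambda=\lambda\mathcal R_\lambda F$. Equation \eqref{eq:resolvent}
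gives
\[
 \lambda\|F_\lambda-F\|_2^2+\cE(F_\lambda,F_\lambda-F)=0.
\]
Hence $\cE(F_\lambda,F_\lambda)\le\cE(F,F)$, and $F_\lambda\to F$ as
$\lambda\to\infty$. Also $\|F_\lambda\|_\infty\le\|F\|_\infty$, so
\eqref{eq:weak-closed} shows that $DF_\lambda\to DF$ weakly. Now suppose
that $H_k\in\cD$, $H_k\to0$ in $L^2$ and $DH_k\to J$ in $\cK$. Then
\[
 \langle\mathsf mDF_\lambda,J\rangle
 =\lim_k\lambda\langle F-F_\lambda,H_k\rangle=0.
\]
It follows that $\langle\mathsf mDF,J\rangle=0$ for all $F\in\cD$.
Taking $F=H_k$ and letting $k\to\infty$ gives $J=0$.

Thus $(\cE,\cD)$ is closable. By Proposition~\ref{prop:core}, its
closure is that of $(\cE,\cC)$, whose definition involves no
quadrangulation. Let $L$ be the generator. Equation \eqref{eq:resolvent}
identifies $\mathcal R_\lambda$ with $(\lambda-L)^{-1}$ on bounded
functions. Therefore
\begin{equation}\label{eq:strong-resolvent}
 (1-L_n)^{-1}E_n\longrightarrow(1-L)^{-1}\quad\text{strongly on }\cH.
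\end{equation}
These are self-adjoint operators with spectrum in $[0,1]$. For $t>0$,
apply the continuous function $r\mapsto e^{-t(1/r-1)}$, extended by zero
at $r=0$. This proves \eqref{eq:semigroup-limit}. Positivity and the
identity $T_t1=1$ pass to the limit, so the closure is a conservative
Dirichlet form. \qed

\subsection{Proof of Theorem~\ref{thm:paths}}

Let $F$ be a smeared observable. The Lyons--Zheng decomposition
\cite{LZ} writes each increment of $F^{(n)}(U^n_t)$ as half the
difference of a forward and a backward martingale increment. By
\eqref{eq:Fn-gradient}, both martingales have bracket density at most
$C_F$. Hence
\[
 \E|F^{(n)}(U^n_t)-F^{(n)}(U^n_{t'})|^4\le C_F|t-t'|^2.
\]
Kolmogorov's criterion gives tightness of each coordinate, and thus of
$X^n_t=(F_k^{(n)}(U_t^n))_k$.

Let $\varphi_0,\dots,\varphi_r$ be bounded continuous functions on
$\R^\N$. By \eqref{eq:Fn-limit}, the functions
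$\varphi_i^n=\varphi_i((F_k^{(n)})_k)\in\cH_n$ converge boundedly in
$L^2$ to $\varphi_i((F_k)_k)$. For $0=t_0<\dots<t_r$, the Markov
property gives
\[
 \E\prod_i\varphi_i(X^n_{t_i})
 =\bigl\langle\varphi_0^n,e^{t_1L_n}\varphi_1^n\cdots
       e^{(t_r-t_{r-1})L_n}\varphi_r^n\bigr\rangle.
\]
By \eqref{eq:semigroup-limit}, this converges to the same expression
with $T_t$ and $\varphi_i$. These are the finite-dimensional
distributions of the stationary Markov process with semigroup $(T_t)$.
It is reversible because $T_t$ is symmetric. \qed

\subsection{Conservation of the bundle type}

For oriented $\Sigma$, principal $G$-bundles are classified by
$\pi_1(G)$, and the field $h$ mixes the different types; compare
\cite{Levy06}. We show that the dynamics preserves each type.

Fix a small $\delta>0$. Suppose that $|U_{\partial P}|<\delta$ for all
plaquettes of $\Lambda_n$, and lift the edge variables to the universal
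cover of $G$. The lifted holonomy of each positively oriented plaquette
is within $\delta$ of a unique $z_P\in\pi_1(G)$. The product
$z_n=\prod_Pz_P$ is independent of the lifts, gauge invariant and
locally constant. If all plaquettes of $\Lambda_{n+1}$ are within
$\delta/4$ of the identity, then $z_n=z_{n+1}$. By
Lemma~\ref{lem:small-loops}(a) and the Borel--Cantelli lemma, $z_n$ is
almost surely eventually constant. Its limit $z_\infty$ is the bundle
type.

Choose a smooth central function $\phi$, supported in $\{|u|<\delta\}$
and equal to one near the identity, with $0\le\phi\le1$. The smooth
functions $\mathbf1_{\{z_n=z\}}\prod_P\phi(U_{\partial P})$ converge to
$\mathbf1_{\{z_\infty=z\}}$, and their gradients have negligible norm.
Proposition~\ref{prop:compactness} gives $D\mathbf1_{\{z_\infty=z\}}=0$.
This indicator is therefore fixed by $T_t$. Conditioning on any type of
positive probability gives a stationary reversible diffusion for that
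bundle.

\section{The heat-bath dynamics}\label{sec:heat-bath}

In this section $\mathsf m=I$. Put $S=-\log\rho_n$, so that
\[
 L_n=\sum_eL_e,\qquad L_e=\Delta_e-\langle\nabla_eS,\nabla_e\rangle.
\]
The heat-bath energy is $\cE_n^\hb(F)=\sum_ec_e\|F-\Pi_eF\|_2^2$. We
compare the two generators on solutions of the Langevin resolvent
equation.

\subsection{Two estimates for single edges}

\begin{lemma}\label{lem:single-edge}
Let $u_n\in\cH_n$ be smooth, with
$\sup_n(\|u_n\|_\infty+\|L_nu_n\|_\infty)<\infty$. Then
\begin{align}
 \cE_n^\hb(u_n)&\le\|\nabla^nu_n\|^2+o(1),\label{eq:hb-upper}\\
 \sum_ec_e^{-1}\|L_eu_n\|_2^2&\le\|\nabla^nu_n\|^2+o(1).
 \label{eq:hb-second}
\end{align}
\end{lemma}

\begin{proof}
Write $u=u_n$ and $\nabla=\nabla^n$. The quantity
$\|\nabla u\|^2=-\langle u,L_nu\rangle$ is bounded.

Given the other edges, $U_e$ has density proportional to
$p_{|P|}(U_eb)p_{|P'|}(U_eb')$ for some $b,b'\in G$. This is the case
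$k=2$ of Lemma~\ref{lem:conditioned}, with $w_1=(U_eb)^{-1}$ and
$w_2=U_eb'$. The product $w_1w_2$ has norm at most
$|U_{\partial P}|+|U_{\partial P'}|$, which exceeds $\eps^{7/8}$ with
negligible probability. Summing \eqref{eq:weak-poincare}, with its sharp
constant, proves \eqref{eq:hb-upper}.

Let $M=\max_P|U_{\partial P}|$ and $\zeta=\min(1,(\eps^{-3/4}M-1)_+)$.
Integration by parts gives
\[
 \E\zeta^2|\nabla u|^2
 =-\E\zeta^2uL_nu-2\E\zeta u\langle\nabla\zeta,\nabla u\rangle.
\]
Young's inequality then yields
\begin{equation}\label{eq:atypical}
 \E\bigl[\mathbf1_{\{M\ge2\eps^{3/4}\}}|\nabla u|^2\bigr]
 \le C\,\E(\zeta^2+|\nabla\zeta|^2).
\end{equation}
The right side is negligible by Lemma~\ref{lem:small-loops}(a).

On $\{M<2\eps^{3/4}\}$, equation \eqref{eq:heat-local} shows that
$-\log p_{|P|}$ has Hessian $(1+o(1))|P|^{-1}$ and gradient
$O(\eps^{-5/4})$ at $U_{\partial P}$. The holonomy $U_{\partial P}$
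depends isometrically on each of its four edges and has bounded second
derivatives. On this event, therefore,
\[
 \Hess_eS\le(1+o(1))c_e,\qquad\Hess S\ge-C\eps^{-5/4}.
\]
Everywhere, the operator norm of $\Hess S$ is $O(\eps^{-4})$ by
\eqref{eq:heat-global}. The Ricci tensor of the product group is
nonnegative and bounded uniformly in $n$. The integrated Bochner
identities are
\begin{align*}
 \|L_nu\|_2^2&=\E|\nabla^2u|^2+\E(\Ric+\Hess S)(\nabla u,\nabla u),\\
 \|L_eu\|_2^2&=\E|\nabla_e^2u|^2
                   +\E(\Ric+\Hess_eS)(\nabla_eu,\nabla_eu).
\end{align*}
With \eqref{eq:atypical}, the first gives
$\E|\nabla^2u|^2\le C\eps^{-5/4}$. Divide the second by $c_e$ and sum.
Since $c_e^{-1}\le C\eps^2$, the second derivatives contribute
$O(\eps^{3/4})$. Another use of \eqref{eq:atypical} proves
\eqref{eq:hb-second}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:heat-bath}}

Let $H\in\cH$ be bounded, and choose smooth, uniformly bounded
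$H_n\in\cH_n$ with $H_n\to H$. Lemma~\ref{lem:single-edge} applies to
$u_n=(1-L_n)^{-1}H_n$. Put
\[
 d_e=c_e(\Pi_e-1)u_n-L_eu_n.
\]
Then $\Pi_ed_e=0$ and
$\langle(\Pi_e-1)u_n,L_eu_n\rangle=\E|\nabla_eu_n|^2$. Expanding the
square and using the lemma, we obtain
\[
 0\le\delta_n^2:=\sum_ec_e^{-1}\|d_e\|_2^2
 =\cE_n^\hb(u_n)-2\|\nabla^nu_n\|^2+\sum_ec_e^{-1}\|L_eu_n\|_2^2
 \le o(1).
\]
The difference $w_n=(1-L_n^\hb)^{-1}H_n-u_n$ satisfies
$(1-L_n^\hb)w_n=\sum_ed_e$. Testing this equation with $w_n$ gives
\[
 \|w_n\|_2^2+\cE_n^\hb(w_n)=\sum_e\langle d_e,w_n-\Pi_ew_n\rangle
 \le\delta_n\,\cE_n^\hb(w_n)^{1/2}.
\]
Hence $\|w_n\|_2\le\delta_n\to0$. By \eqref{eq:strong-resolvent},
$(1-L_n^\hb)^{-1}E_n$ converges strongly to the resolvent for
$g_\square$. The functional calculus used in
Section~\ref{sec:proof-form} gives convergence of the semigroups. \qed

\appendix
\section{Estimates for holonomies}\label{app:loops}

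\subsection{Proof of Lemma~\ref{lem:small-loops}}

Consider a connected polygonal graph in a square $Q$ which contains
$\partial Q$. Apply (Y2) to its union with $\Lambda_0$, and bound the
factors belonging to the other squares by a constant. The law of its
edge variables is then at most $C$ times the planar probability
\begin{equation}\label{eq:planar}
 \prod_{\text{faces }P\subset Q}p_{|P|}(U_{\partial P})\,dU,
\end{equation}
with $C$ independent of the graph. Under \eqref{eq:planar}, the holonomy
of a face $P$ has density $p_{|P|}$. Thus \eqref{eq:heat-global}
proves~(a).

For (b), we may assume that the monotone coordinate is the first. By
(Y3) we may also assume that the paths are polygonal. Form a graph from
$\partial Q$, the two paths, and the vertical lines through their
vertices and intersection points. Following \cite{Driver}, fix the gauge
so that all vertical edges and the lower side of $Q$ are trivial. Under
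\eqref{eq:planar}, different vertical strips are then independent. In
each strip the successive edges form a random walk with heat-kernel
steps.

Write $h(\gamma)=b_1\cdots b_r$ and $h(\gamma')=b_1'\cdots b_r'$, with
one factor for each strip. The pairs $(b_i,b_i')$ are independent, and
$b_ib_i'^{-1}$ has law $p_{t_i}$, where $t_i$ is the area between the
paths in that strip. If $w=b_2\cdots b_r(b_2'\cdots b_r')^{-1}$, then
\[
 h(\gamma)h(\gamma')^{-1}=(b_1wb_1^{-1})(b_1b_1'^{-1}).
\]
By induction and centrality, this variable has law $p_t$ with
$t=\sum t_i$. Its mean square distance from the identity is at most
$Ct$. This proves~(b).

For (c), take loops whose lengths tend to zero. Along a subsequence
their base points converge. Conjugating by short paths moves the base
points to the limit and does not change $|h(\ell)|$. The resulting loops
converge to the constant loop in the sense of (Y3). \qed

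\subsection{Proof of Lemma~\ref{lem:staircase}}

The distance on $G$ is bi-invariant, so the error is subadditive when
$[0,l\eps]$ is divided at multiples of $\eps$. Since $\gamma$ is a
transverse piecewise immersion, there is such a division into a bounded
number of intervals of two kinds.

An interval of the first kind has length $O(\eps)$. Its error is the
holonomy of a loop of length $O(\eps)$, to which
Lemma~\ref{lem:small-loops}(c) applies.

On an interval of the second kind, $\gamma$ stays in one square, at a
distance of at least $C\eps$ from its sides, and one coordinate has
derivative bounded away from zero. Here $C$ is large enough that the
corresponding blocks of $\gamma^n$ stay in the square. Rounding is
monotone, and so are shortest lattice paths. Hence this coordinate is
also monotone along $\gamma^n$. Remove end pieces of length $O(\eps)$
from the two paths, so that the coordinate has the same range on both.
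Join their endpoints by segments on which it is constant. The area
between the resulting paths is $O(\eps)$, so
Lemma~\ref{lem:small-loops}(b) bounds their contribution by
$C\eps^{1/2}$. The removed pieces give two loops of length $O(\eps)$,
which are again covered by Lemma~\ref{lem:small-loops}(c). All these
bounds are uniform in $l$. \qed

\end{document}
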